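\documentclass{amsart}
\usepackage{amsthm,amssymb,mathrsfs,fullpage,enumerate}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\et}{\text{\textup{\'et}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{definition}{Definition}[subsection]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
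\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{notation}[definition]{Notation}

\begin{document}

\title{The Mahler--Manin problem for abelian varieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We prove a Schanuel-type inequality for the multiplicative periods of totally degenerate abelian varieties in characteristic $p$. It implies that over a global function field, multiplicatively independent periods are algebraically independent. This settles the function field case of the Mahler--Manin problem in every dimension, extending Voloch's transcendence theorem for Tate curves. We also prove the function field analogue of Bertrand's conjecture on values of the $j$-function, for any number of arguments, and the algebraic independence of theta values at independent points of an elliptic curve. The proofs compare two liftings of the periods to a completed multiplicative group, which are told apart by their Frobenius weights.
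\end{abstract}

\maketitle

\section{Introduction}

 \subsection{Aims of the paper}

  Let $A$ be an abelian variety over a global field, with totally degenerate reduction at some finite place. Locally at this place, $A$ is the quotient of a torus by a lattice, and the coordinates of the lattice points are the \emph{multiplicative periods} of $A$. An elliptic curve has a single basic period $q$, and the Mahler--Manin conjecture asserts that $q$ and $j(q)$ cannot both be algebraic. This was proved over number fields by Barr\'e-Sirieix, Diaz, Gramain and Philibert \cite{BDGP}, and over function fields by Voloch \cite{voloch}.

  The same question can be asked when $A$ has higher dimension. There are then several periods, and one wants to know all the algebraic relations between them. In the opposite direction, Bertrand \cite{bertrand} has conjectured that $j(q_1)$ and $j(q_2)$ are algebraically independent whenever $q_1, q_2$ are algebraic and multiplicatively independent. Our goal is to solve both problems over function fields, as consequences of lower bounds for the transcendence degree of the field generated jointly by the moduli of $A$ and its periods. The method is special to characteristic $p$, and the problems over number fields remain open.

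 \subsection{Statement of results}

  Let $p$ be any prime, let $k = \overline{\mathbf{F}}_p$, and let $C$ be an algebraic closure of $k((t))$, with its valuation $\ord$. We write $\KK$ for the algebraic closure of $\Fp(t)$ in $C$; this plays the role of the field of algebraic numbers.

  An abelian variety $A / C$ of dimension $g \ge 1$ is \emph{totally degenerate} if, over some finite extension of $k((t))$, it has a rigid-analytic uniformisation $T / \Lambda$. Here $T$ is a split torus of dimension $g$ and $\Lambda \cong \ZZ^g$ is a lattice, so the pairing $(\chi, \lambda) \mapsto \ord \chi(\lambda)$ between $X^*(T)$ and $\Lambda$ is non-degenerate. Given points $P_1, \dots, P_s \in A(C)$, with $s \ge 0$, we choose preimages $u_i \in T(C)$. The \emph{period group} is the subgroup $\Gamma \subset C^\times$ generated by the $\chi(\lambda)$ and the $\chi(u_i)$, for $\chi \in X^*(T)$ and $\lambda \in \Lambda$.

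  \begin{theorem}
   \label{thmA}
   Let $K$ be a subfield of $C$, containing $k$, over which $A$ and the $P_i$ are defined. Then
   \[ \trdeg_k K(\Gamma) \ge \rank \Gamma + 1. \]
   In particular, if $A$ and the $P_i$ are defined over $\KK$, then any multiplicatively independent elements of $\Gamma$ are algebraically independent over $\KK$.
  \end{theorem}

  The bound is attained whenever $K \subset \KK$. For Hilbert and Siegel modular varieties, we can replace the rank of $\Gamma$ by the dimension of the moduli space, so that no multiplicative independence has to be assumed.

  \begin{theorem}
   \label{thmB}
   Let $A$, $K$ and $\Gamma$ be as above, with $s = 0$.
   \begin{enumerate}[(i)]
    \item If $\End(A) \otimes \QQ$ is a product of totally real fields, of total degree $g$, then $\trdeg_k K(\Gamma) \ge g + 1$.
    \item Suppose that $A$ has a model over a finitely generated subfield of $K$ whose $\ell$-adic Galois image is Zariski dense in $\GSp_{2g}$, for some $\ell \ne p$. Then $\trdeg_k K(\Gamma) \ge \tfrac{g(g+1)}{2} + 1$.
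   \end{enumerate}
   In particular, let $q_1, \dots, q_n \in C^\times$ have positive valuation, and suppose that $q_i^a \ne q_{i'}^b$ for all $i \ne i'$ and all integers $a, b \ge 1$. Then
   \begin{equation}
    \label{eq:modular}
    \trdeg_k k\big(q_1, \dots, q_n, j(q_1), \dots, j(q_n)\big) \ge n + 1.
   \end{equation}
  \end{theorem}

  If the $q_i$ lie in $\KK$, then \eqref{eq:modular} says that the $j(q_i)$ are algebraically independent over $\KK$; for $n = 2$ this is the analogue of Bertrand's conjecture. If instead the $j(q_i)$ lie in $\KK$, it says that the periods of pairwise non-isogenous Tate curves over $\KK$ are algebraically independent.

  Our last result concerns the theta function of a Tate curve $E = \Gm / q^{\ZZ}$,
  \[ \theta(z) = (1 - z) \prod_{n \ge 1} \frac{(1 - q^n z)(1 - q^n z^{-1})}{(1 - q^n)^2}. \]

  \begin{theorem}
   \label{thmC}
   Suppose that $E$ is defined over $\KK$, and that $u_1, \dots, u_s \in C^\times$ map to $\ZZ$-linearly independent points of $E(\KK)$. Then the $\tfrac{(s+1)(s+2)}{2}$ elements
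   \[ q, \qquad u_i,\ \theta(u_i) \quad (1 \le i \le s), \qquad \theta(u_i u_j) \quad (1 \le i < j \le s) \]
   are algebraically independent over $\KK$.
  \end{theorem}

  All three theorems are proved in the same way. The periods define classes in the $p$-adic completion of the multiplicative group of a local field, and these classes have two global liftings. One is tautological, since the periods are elements of $K(\Gamma)$. The other is the extension class of a $p$-divisible group. The difference of the two is locally trivial, and we show that a field of transcendence degree $d$ carries at most $d - 1$ independent locally trivial classes (Proposition \ref{prop:bound}). On the other hand, the two liftings cannot cancel, because the Galois group acts on them differently.

 \subsection{Relations to other work}

  The closest earlier work is Voloch's \cite{voloch}. He proves that $q$ is transcendental for a Tate curve over $\KK$, and also that any preimage $u$ of a non-torsion algebraic point is transcendental. The idea of recognising the periods modulo $p^n$-th powers inside the Igusa tower, and of exploiting the Galois action there, is his. Proofs of the transcendence of $q$ using automata were given by Thakur \cite{thakur} and by Allouche and Thakur \cite{AT}. We know of no earlier result giving the algebraic independence of two such quantities. The extension classes we use are the Serre--Tate parameters, whose relation to $p$-adic monodromy was developed by Chai \cite{chai}.

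  Proposition \ref{prop:bound} is a characteristic $p$ form of Ax's theorem \cite{ax}, and its proof adapts his argument with logarithmic differentials. Kowalski \cite{kowalski} has proved theorems of this kind for formal maps which are limits of rational maps, and the case $d = 1$ is essentially the function field analogue of Leopoldt's conjecture (cf.~\cite{kisilevsky}). We need a version for infinite separable extensions, and we prove it directly. In characteristic 0, functional transcendence theorems of the same shape as \eqref{eq:modular} are due to Pila and Tsimerman \cite{PT} and to Mok, Pila and Tsimerman \cite{MPT}, whose methods are complex-analytic.

\section{Preliminaries on Kummer classes}

 For a field $L$ of characteristic $p$, we write $L^{\sep}$ for a separable closure and $\Gal(L)$ for the absolute Galois group. The letter $F$ will always denote a finite extension of $k((t))$ inside $C$. Such a field is again a field of Laurent series over $k$, so $\bigcap_n F^{p^n} = k$.

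 \subsection{Completed multiplicative groups}

  \begin{definition}
   For a field $L$ of characteristic $p$, we set
   \[ H(L) = \varprojlim_n L^\times / (L^\times)^{p^n} = \varprojlim_n H^1_{\mathrm{fppf}}(L, \mu_{p^n}). \]
   We regard this as a $\Zp$-module, written additively.
  \end{definition}

  \begin{lemma} \
   \label{lem:H}
   \begin{enumerate}[(i)]
    \item The module $H(L)$ is torsion-free, $\bigcap_n p^n H(L) = 0$, and $H(L) / p H(L) = L^\times / (L^\times)^p$.
    \item If $L' / L$ is separable algebraic, then $H(L) \to H(L')$ is injective.
    \item If $L$ is finitely generated over $k$, and $\Gamma \subset L^\times$ is finitely generated of rank $r$, then the $\Zp$-span of $\Gamma$ in $H(L)$ has rank $r$.
   \end{enumerate}
  \end{lemma}

  \begin{proof}
   Part (i) holds for the $p$-adic completion of any abelian group without $p$-torsion. For (ii), an element of $L$ with a $p^n$-th root in $L'$ already has one in $L$. For (iii), let $D$ be the group of Weil divisors on a normal projective model of $L$. The kernel of the divisor map is the torsion group $k^\times$. So the image of $\Gamma$ has rank $r$, and it lies in a direct summand $D_0 \subset D$ of finite rank. It remains to note that $D_0 \otimes \Zp$ injects into the $p$-adic completion of $D$.
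  \end{proof}

 \subsection{Ordinary $p$-divisible groups}

  Let $\cG$ be an ordinary $p$-divisible group over $L$, that is, an extension of an \'etale group $\cG^{\et}$ by a group $\cG^0$ of multiplicative type. We attach to it the $\Gal(L)$-modules
  \[ X = \Hom_{L^{\sep}}(\cG^0, \mu_{p^\infty}), \qquad Y = \varprojlim_n \cG^{\et}[p^n](L^{\sep}). \]
  Let $\chi \in X$ and $y = (y_n) \in Y$. The fibre of $\cG[p^n]$ over $y_n$ is a torsor under $\cG^0[p^n]$, and its pushout along $\chi$ is a $\mu_{p^n}$-torsor over $L^{\sep}$. Multiplication by $p$ makes these torsors compatible as $n$ varies.

  \begin{definition}
   The \emph{Kummer class} of $\cG$ is the $\Zp$-linear map $\kappa : X \otimes_{\Zp} Y \to H(L^{\sep})$ sending $\chi \otimes y$ to this system of torsors.
  \end{definition}

  The construction commutes with extension of the base field, and $\kappa$ is $\Gal(L)$-equivariant by transport of structure. If $L \subset L' \subset L^{\sep}$ and $\Gal(L')$ acts trivially on $X$ and $Y$, then the torsors are defined over $L'$, so $\kappa$ takes values in $H(L')$.

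 \subsection{Uniformised 1-motives}

  We consider 1-motives $M = [\ZZ^s \xrightarrow{\rho} G]$, where $G$ is a semi-abelian variety. Such a motive has a $p$-divisible group \cite[\S 10.1]{deligne}, whose $p^n$-torsion is
  \[ M[p^n] = \{ (a, z) \in \ZZ^s \times G : \rho(a) = p^n z \} \,/\, \{ (p^n a, \rho(a)) : a \in \ZZ^s \}. \]
  This is an extension of $(\ZZ / p^n)^s$ by $G[p^n]$.

  \begin{definition}
   A \emph{uniformisation} of a 1-motive $M / F$ consists of a split torus $T$, a discrete free subgroup $\Lambda \subset T(F)$, an isomorphism $T / \Lambda \cong G^{\mathrm{an}}$, and a lifting of $\rho$ to $T(F)$. We write $Y_{\ZZ} = \Lambda \oplus \ZZ^s$, with its map $\tilde\rho : Y_{\ZZ} \to T(F)$. The \emph{periods} of $M$ are the elements
   \[ \langle \chi, y \rangle = \chi(\tilde\rho(y)) \in F^\times \qquad (\chi \in X^*(T),\ y \in Y_{\ZZ}). \]
  \end{definition}

  \begin{proposition}[{cf.~\cite{raynaud}}]
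   \label{prop:local}
   If $M / F$ is uniformised, then $M[p^\infty]$ is ordinary. We have $X = X^*(T) \otimes \Zp$ and $Y = Y_{\ZZ} \otimes \Zp$, with trivial action of $\Gal(F)$, and $\kappa(\chi \otimes y)$ is the class of $\langle \chi, y \rangle$ in $H(F)$.
  \end{proposition}

  \begin{proof}
   The map $[Y_{\ZZ} \to T] \to [\ZZ^s \to G]$ is a quasi-isomorphism of complexes of rigid-analytic groups. So it induces an isomorphism between their $p^n$-torsion groups, and this is algebraic because both groups are finite over $F$. The $p^n$-torsion of $[Y_{\ZZ} \to T]$ is an extension of $Y_{\ZZ} / p^n$ by $T[p^n]$, whose fibre over $y$ is the scheme of $p^n$-th roots of $\tilde\rho(y)$. Pushing out along $\chi$ gives the scheme of $p^n$-th roots of $\langle \chi, y \rangle$.
  \end{proof}

\section{A bound for locally trivial classes}

 In this section $L$ is a field with $k \subset L \subset F$, which is separable algebraic over a finitely generated extension of $k$. We set $d = \trdeg_k L$, and we assume $d \ge 1$. Our goal is to bound the module
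 \[ N = \ker\big( H(L) \to H(F) \big). \]

 \subsection{A tower of subfields}

  For $n \ge 0$, let $L_n = L \cap F^{p^n}$. We have $L^{p^n} \subset L_n \subset L$ and $[L : L^p] = p^d$, so $L / L_n$ is finite and $[L_n : L_n^p] = p^d$. Hence the space $\Omega^1_{L_n}$ of absolute differentials has dimension $d$ over $L_n$.

  Let $f \in N$, and let $f_m \in L^\times$ represent $f$ modulo $p^m$-th powers. Then $f_m$ is a $p^m$-th power in $F$, so $f_m \in L_m$. The element $f_{n+1}$ is well-defined modulo $(L^\times)^{p^{n+1}}$, which is contained in $(L_n^\times)^p$. We may therefore make the following definition.

  \begin{definition}
   For $f \in N$, we set $\omega_n(f) = \dlog f_{n+1} \in \Omega^1_{L_n}$. We let $W_n$ be the $L_n$-span of $\omega_n(N)$.
  \end{definition}

  \begin{lemma} \
   \label{lem:tower}
   \begin{enumerate}[(i)]
    \item The maps $\omega_n$ are additive, and the kernel of $\omega_0$ is $pN$.
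    \item The natural map $\Omega^1_{L_{n+1}} \to \Omega^1_{L_n}$ sends $\omega_{n+1}(f)$ to $\omega_n(f)$.
    \item For all large $n$ we have $\dim W_n \le d - 1$.
   \end{enumerate}
  \end{lemma}

  \begin{proof}
   Additivity is clear. We have $\omega_0(f) = 0$ if and only if $f_1 \in L^p$, that is, $f \in p H(L)$. Since $H(F)$ is torsion-free, $N \cap pH(L) = pN$, and this proves (i). Part (ii) holds because $f_{n+2}$ is an admissible choice for $f_{n+1}$.

   For (iii), consider the $L_n$-linear map $\Omega^1_{L_n} \to \Omega^1_{F^{p^n}}$. It kills $W_n$, since $f_{n+1}$ is a $p$-th power in $F^{p^n}$. Choose $z \in L$ not in $k$, and let $e$ be maximal with $z \in F^{p^e}$. For $n \ge e$, the element $z^{p^{n-e}}$ lies in $L_n$ and is not a $p$-th power in $F^{p^n}$. So the map is non-zero, and $W_n$ is a proper subspace.
  \end{proof}

 \subsection{The rank of the kernel}

  \begin{proposition}
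   \label{prop:bound}
   The $\Zp$-module $N$ is free of rank at most $d - 1$.
  \end{proposition}

  \begin{proof}
   By Lemma \ref{lem:tower}(ii), a linear relation between forms $\omega_{n+1}(f)$ gives a relation between the forms $\omega_n(f)$ with the same coefficients. So $\dim W_n$ is non-decreasing. By (iii), it takes a constant value $m \le d - 1$ for all $n \ge n_0$, say. Choose $e_1, \dots, e_m \in N$ such that the $\omega_{n_0}(e_i)$ are a basis of $W_{n_0}$. Then the $\omega_n(e_i)$ are a basis of $W_n$ for every $n \ge n_0$.

   Let $f \in N$, and for $n \ge n_0$ write
   \[ \omega_n(f) = \sum_i h_{i, n}\, \omega_n(e_i), \qquad h_{i, n} \in L_n. \]
   Mapping this relation to $\Omega^1_{L_{n_0}}$, we see that $h_i = h_{i, n}$ does not depend on $n$. Hence $h_i \in \bigcap_n F^{p^n} = k$. The Cartier operator of $L_{n_0}$ is $p^{-1}$-linear and fixes logarithmic forms. Applying it to the relation at level $n_0$ gives $h_i^{1/p} = h_i$, so $h_i \in \Fp$.

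   Let $a_i \in \ZZ$ lift $h_i$. Then $f - \sum a_i e_i$ is killed by $\omega_{n_0}$, hence by $\omega_0$, so it lies in $pN$. Iterating, we find $b_i \in \Zp$ with $f - \sum b_i e_i \in \bigcap_n p^n N = 0$. Thus the torsion-free module $N$ is generated by $e_1, \dots, e_m$.
  \end{proof}

\section{Estimation of the transcendence degree}

 \subsection{Two liftings of the periods}
  \label{sect:lifts}

  Let $M / F$ be a uniformised 1-motive with $\Lambda \ne 0$, and let $\Gamma \subset F^\times$ be the group generated by its periods. We fix a model of $M$ over a subfield $K_0 \subset F$ which is finitely generated over $\Fp$.

  \begin{notation} \
   \begin{itemize}
    \item We let $L_0 = K_0(\Gamma)$ and $d = \trdeg_{\Fp} L_0$. Some period has non-zero valuation, so $d \ge 1$.
    \item We let $L_0^{\sep}$ be the separable closure of $L_0$ in $C$, and $L = F \cap L_0^{\sep}$.
    \item We write $B = X \otimes_{\Zp} Y$, and $\kappa : B \to H(L_0^{\sep})$ for the Kummer class of $M[p^\infty]$ over $L_0$.
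    \item We write $\beta : B \to H(L_0)$ for the $\Zp$-linear map sending $\chi \otimes y$, for $\chi \in X^*(T)$ and $y \in Y_{\ZZ}$, to the class of $\langle \chi, y \rangle \in L_0^\times$.
   \end{itemize}
  \end{notation}

  By Lemma \ref{lem:H}(ii) we may regard both maps as taking values in $H(L_0^{\sep})$. Note that $\kappa$ is equivariant for $\Gal(L_0)$, whereas the values of $\beta$ are \emph{fixed} by $\Gal(L_0)$. The rank of a linear map will mean the $\Zp$-rank of its image.

  \begin{proposition}
   \label{prop:difference}
   We have $d \ge \rank(\beta - \kappa) + 1$.
  \end{proposition}

  \begin{proof}
   The image of $\Gal(F)$ in $\Gal(L_0)$ is $\Gal(L)$. So $\Gal(L)$ acts trivially on $X$ and $Y$, by Proposition \ref{prop:local}, and $\kappa$ takes values in $H(L)$. By the same proposition, $\beta$ and $\kappa$ become equal in $H(F)$. The field $L$ is separable algebraic over $k L_0$, so Proposition \ref{prop:bound} applies to it and bounds the image of $\beta - \kappa$.
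  \end{proof}

 \subsection{Frobenius weights}

  We suppose for the rest of this section that $G = A$ is an abelian variety.

  \begin{lemma}
   \label{lem:weights}
   There is an element $\varphi \in \Gal(L_0)$ which does not have 1 as an eigenvalue on $B$.
  \end{lemma}

  \begin{proof}
   We can spread out $A$ to an ordinary abelian scheme, and $\rho$ to a family of sections, over a normal integral scheme $S$ of finite type over $\Fp$ with function field $L_0$. Then $X$ and $Y$ are representations of $\pi_1(S)$. Let $\varphi$ lift the arithmetic Frobenius at a closed point, with residue field of order $Q$.

   The module $Y$ is an extension of the trivial module $\Zp^s$ by the \'etale $p$-adic Tate module of $A$, and $X$ is the \'etale $p$-adic Tate module of the dual abelian variety. On each of these Tate modules, the eigenvalues of $\varphi$ are the $p$-adic unit roots $\alpha_1, \dots, \alpha_g$ of the Frobenius polynomial of the fibre. So every eigenvalue on $B$ has the form $\alpha_i \alpha_j$ or $\alpha_i$. By Weil's theorem these are algebraic numbers of complex absolute value $Q$ or $Q^{1/2}$.
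  \end{proof}

  \begin{corollary}
   \label{cor:main}
   We have $d \ge \max(\rank \Gamma, \rank \kappa) + 1$.
  \end{corollary}

  \begin{proof}
   Since $\varphi - 1$ is invertible on $B \otimes \Qp$, it is invertible on the quotient $\kappa(B) \otimes \Qp$. If $\beta(b) = \kappa(b)$, then $\kappa(b)$ is fixed by $\varphi$, and it is therefore zero, as $H(L_0^{\sep})$ is torsion-free. Thus
   \[ \ker(\beta - \kappa) = \ker \beta \cap \ker \kappa. \]
   By Lemma \ref{lem:H}(ii) and (iii), applied to $k L_0$, the rank of $\beta$ is $\rank \Gamma$. We conclude by Proposition \ref{prop:difference}.
  \end{proof}

  \begin{proof}[Proof of Theorem \ref{thmA}]
   Let $M = [\ZZ^s \to A]$ be defined by the $P_i$. It has a model over a finitely generated subfield $K_0 \subset K$. Choose $F$ containing $K_0$, and large enough that this model is uniformised over $F$. Since $k L_0 \subset K(\Gamma)$, the inequality follows from Corollary \ref{cor:main}.

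   For the last assertion, extend the given elements to a maximal multiplicatively independent family $\gamma_1, \dots, \gamma_r$ in $\Gamma$. The field $\KK(\Gamma)$ is algebraic over $\KK(\gamma_1, \dots, \gamma_r)$, and we have just shown that its transcendence degree over $\KK$ is at least $r$.
  \end{proof}

 \subsection{The rank of the Kummer class}

  We now take $s = 0$, and give lower bounds for $\rank \kappa$. We shall use two facts about $\ker \kappa$. Firstly, it is stable under $\Gal(L_0)$. Secondly, by Proposition \ref{prop:local}, it is killed by the linear form
  \[ \nu : B \to \Qp, \qquad \nu(\chi \otimes \lambda) = \ord \chi(\lambda). \]
  We fix a polarisation of $A$ over $K_0$. It identifies $X \otimes \Qp$ with $Y \otimes \Qp$ as a Galois module, and it makes $\nu$ a positive definite symmetric form on $\Lambda$ (see \cite{BL}).

  \begin{proposition}
   \label{prop:RM}
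   Suppose that $R = \End(A_C) \otimes \QQ$ is a product of totally real fields, of total degree $g$, and that all endomorphisms are defined over $K_0$. Then $\rank \kappa \ge g$.
  \end{proposition}

  \begin{proof}
   The algebra $R$ acts faithfully on $\Lambda \otimes \QQ$ and on $X^*(T) \otimes \QQ$, so both are free of rank 1 over $R$. After extending scalars to $\overline{\QQ}_p$, the modules $X$ and $Y$ are therefore sums of lines $X_\tau$ and $Y_\tau$, indexed by the $g$ homomorphisms $\tau : R \to \overline{\QQ}_p$. The Rosati involution is trivial on $R$, so $\Gal(L_0)$ acts on $X_\tau$ and $Y_\tau$ by the same character $\psi_\tau$. The pairing $\nu$ is non-degenerate and $R$-balanced, so it is non-zero on each line $X_\tau \otimes Y_\tau$. If the characters $\psi_\tau^2$ are distinct, then any subrepresentation of $\bigoplus_\tau X_\tau \otimes Y_\tau$ is a sum of some of these lines, and it follows that $\kappa$ is injective on this $g$-dimensional space.

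   Suppose instead that $\psi_\tau^2 = \psi_{\tau'}^2$ with $\tau \ne \tau'$. Then $\psi_\tau = \psi_{\tau'}$ over an extension $L_0'$ of $L_0$ of degree at most 2. Spread out $A$ and its endomorphisms over a model of $L_0'$, as in Lemma \ref{lem:weights}, and let $\pi$ be the Frobenius endomorphism of a fibre over a field of order $Q$. For $\ell \ne p$, the Tate module $V_\ell A$ is free of rank 2 over $R \otimes \QQ_\ell$, and $\pi$ has determinant $Q$ on it. So $a = \pi + Q / \pi$ acts as the trace of $\pi$, which lies in $R \otimes \QQ_\ell$; as $a$ is also an endomorphism of the fibre, it lies in $R$. Letting $a$ act on $Y_\tau$ and on $Y_{\tau'}$, we find that $\tau(a) = \tau'(a)$.

   This holds at every closed point. By the Chebotarev density theorem, two of the $g$ two-dimensional summands of $V_\ell A \otimes \overline{\QQ}_\ell$ cut out by $R$ have the same character. Now the theorem of Zarhin and Mori (see \cite{zarhin}) states that over a finitely generated field of characteristic $p$, the Galois module $V_\ell A$ is semisimple, with endomorphism algebra $\End(A) \otimes \QQ_\ell$. So the two summands are isomorphic, which contradicts the commutativity of $R$.
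  \end{proof}

  \begin{proposition}
   \label{prop:generic}
   Suppose that the image of $\Gal(L_0)$ acting on $V_\ell A$ is Zariski dense in $\GSp_{2g}$. Then $\rank \kappa \ge \tfrac{g(g+1)}{2}$.
  \end{proposition}

  \begin{proof}
   We first deduce from results of D'Addezio that $\Gal(L_0)$ has Zariski dense image in $\GL(Y \otimes \Qp)$. Spread out $A$ to an ordinary abelian scheme over a smooth, geometrically connected variety over a finite field. Its first crystalline cohomology is an overconvergent $F$-isocrystal \cite{etesse}, with the same Frobenius polynomials as the $\ell$-adic cohomology. For compatible semisimple coefficient objects, the identity component of the arithmetic monodromy group, together with its tautological representation, is independent of the prime, $p$ included \cite{daddezio20}. So the semisimplification of our $F$-isocrystal has monodromy $\GSp_{2g}$. In particular it is irreducible, and thus equal to the $F$-isocrystal itself. The geometric monodromy group is normal with commutative quotient (\emph{op.cit.}), so it contains $\Sp_{2g}$.

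   By the parabolicity theorem \cite[Theorem 1.1.1]{daddezio23}, the monodromy group of the underlying convergent isocrystal is the stabiliser of the slope filtration in this geometric group. It therefore acts on the unit-root part through the whole of $\GL_g$. The monodromy group of a unit-root $F$-isocrystal is the Zariski closure of the image of the associated $p$-adic representation \cite{crew}, which in our case is the dual of $Y$. This proves the claim.

   It follows that the symmetric tensors form an irreducible subrepresentation of $B \otimes \Qp \cong (Y \otimes \Qp)^{\otimes 2}$. Since $\nu$ does not vanish on them, they meet $\ker \kappa$ trivially.
  \end{proof}

  \begin{proof}[Proof of Theorem \ref{thmB}]
   Choose $K_0$ and $F$ as in the proof of Theorem \ref{thmA}. For (i), we may replace $K$ and $K_0$ by finite extensions over which all endomorphisms are defined, and then apply Corollary \ref{cor:main} and Proposition \ref{prop:RM}. For (ii), we take $K_0$ to be the given field. The image of $\Gal(L_0)$ in $\Gal(K_0)$ is open, because $L_0 / K_0$ is finitely generated, and $\GSp_{2g}$ is connected. So Proposition \ref{prop:generic} applies.

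   Finally, a Tate curve has endomorphism ring $\ZZ$, and the Tate curves with periods $q, q'$ are isogenous if and only if $q^a = q'^b$ for some $a, b \ge 1$ \cite{tate}. So \eqref{eq:modular} is part (i) for the product of the curves $\Gm / q_i^{\ZZ}$, with $K = k(j(q_1), \dots, j(q_n))$.
  \end{proof}

\section{Values of the theta function}

 We now prove Theorem \ref{thmC}. Let $P_i \in E(\KK)$ be the image of $u_i$. We shall realise the theta values as periods of a 1-motive whose semi-abelian part contains a torus. Lemma \ref{lem:weights} fails for such a motive, so we shall need a closer look at the Galois action.

 \subsection{Construction of the 1-motive}

  \begin{lemma}
   \label{lem:parameter}
   There is a rational function $\xi$ on $E$, defined over $\KK$, whose expansion at the origin is $\xi = (1 - z) + O\big((1-z)^2\big)$.
  \end{lemma}

  \begin{proof}
   It suffices to show that the invariant derivation $\partial = z \tfrac{\mathrm{d}}{\mathrm{d}z}$ is defined over $\KK$. Write $\partial = c\, \partial_0$, with $\partial_0$ an invariant derivation over $\KK$, so that $\partial_0^p = h \partial_0$ for some $h \in \KK$. Since $\partial^p = \partial$, we have $c^{p-1} h = 1$, and hence $c \in \KK$.
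  \end{proof}

  The function $\theta$ has simple zeros at the points of $q^{\ZZ}$ and no others. It satisfies $\theta(qz) = -z^{-1} \theta(z)$, and $\theta(z) / (1 - z)$ takes the value 1 at $z = 1$. For $1 \le j \le s$, set
  \[ f_j(z) = \frac{\theta(u_j z)}{\theta(u_j) \theta(z)}, \qquad G_j = \Gm^2 / (q, u_j^{-1})^{\ZZ}. \]

  \begin{lemma}
   The group $G_j$ is the analytification of an extension of $E$ by $\Gm$ defined over $\KK$, in such a way that each $(u_i, f_j(u_i))$ maps to a $\KK$-rational point.
  \end{lemma}

  \begin{proof}
   We have $f_j(qz) = u_j^{-1} f_j(z)$. So $z \mapsto (z, f_j(z))$ descends to a meromorphic section $\eta$ of the $\Gm$-torsor $G_j \to E$, with divisor $(-P_j) - (0)$. A torsor with a meromorphic section is determined by the divisor, up to unique isomorphism, so the pair $(G_j, \eta)$ is algebraic and defined over $\KK$. The identity element of $G_j$ is the value of $\xi \eta$ at the origin, which is a $\KK$-point.

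   A $\Gm$-torsor of degree 0 on $E$, with a chosen rational point above the origin, has a group law making it an extension of $E$ with that point as identity. This law is defined over $\KK$. It is unique, even among analytic group laws, because analytic functions on $E \times E$ are constant. Finally, $(u_i, f_j(u_i))$ maps to $\eta(P_i)$, and $P_i \ne 0, -P_j$.
  \end{proof}

  Let $G$ be the fibre product of the $G_j$ over $E$. It is the quotient of $T = \Gm^{1+s}$, with coordinates $z_0, \dots, z_s$, by the group generated by $y_0 = (q, u_1^{-1}, \dots, u_s^{-1})$. The points $y_i = (u_i, f_1(u_i), \dots, f_s(u_i))$, for $1 \le i \le s$, define a uniformised 1-motive $M = [\ZZ^s \to G]$, which has a model over a finite extension $K_0$ of $\Fp(t)$. With the basis $\chi_0 = z_0$, $\chi_j = z_j^{-1}$ ($1 \le j \le s$) of $X^*(T)$, its period matrix is symmetric:
  \[
   \langle \chi_0, y_0 \rangle = q, \qquad
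   \langle \chi_0, y_i \rangle = \langle \chi_i, y_0 \rangle = u_i, \qquad
   \langle \chi_j, y_i \rangle = \frac{\theta(u_i) \theta(u_j)}{\theta(u_i u_j)}.
  \]

  \begin{lemma}
   \label{lem:duplication}
   The periods of $M$ lie in the field generated over $\KK$ by the elements listed in Theorem \ref{thmC}.
  \end{lemma}

  \begin{proof}
   We need only account for $\theta(u_i^2)$. The function $z\, \theta(z^2) / \theta(z)^4$ is invariant under $z \mapsto qz$. Its divisor on $E$ is $[2]^*(0) - 4(0)$, and its leading coefficient at the origin with respect to $\xi$ lies in $\Fp^\times$. So it is defined over $\KK$, and $\theta(u_i^2) \in \KK^\times \cdot u_i^{-1} \theta(u_i)^4$.
  \end{proof}

 \subsection{The Galois action}

  We use the notation of \S\ref{sect:lifts} for this motive, enlarging $K_0$ so that $E$, the $P_i$ and the extensions $G_j$ are defined over it.

  \begin{lemma}
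   \label{lem:action}
   We have $\kappa(\chi_i \otimes y_j) = \kappa(\chi_j \otimes y_i)$ for all $i, j$. Moreover, there are a character $\psi$ of $\Gal(L_0)$, with $\psi^2 \ne 1$, and functions $c_i : \Gal(L_0) \to \Zp$ such that
   \[ \sigma y_0 = \psi(\sigma) y_0, \qquad \sigma y_i = y_i + c_i(\sigma) y_0 \quad (1 \le i \le s), \]
   and the same formulae hold with $\chi_0, \chi_i$ in place of $y_0, y_i$.
  \end{lemma}

  \begin{proof}
   The map $\kappa$ takes values in $H(F \cap K_0^{\sep})$. This injects into $H(F)$, by the case $d = 1$ of Proposition \ref{prop:bound}. So the symmetry of $\kappa$ follows from that of the period matrix.

   The lines spanned by $y_0$ and $\chi_0$ are both isomorphic to the \'etale Tate module of $E$, since $E$ is self-dual, and the action on the quotients by these lines is trivial. This gives the formulae, except that the $\chi_i$ might involve different functions $c_i'$. Lemma \ref{lem:weights}, applied to $E$, shows that $\psi^2 \ne 1$. Applying $\sigma$ to the element $\chi_0 \otimes y_i - \chi_i \otimes y_0$ of $\ker \kappa$, we find that
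   \[ \big(c_i(\sigma) - c_i'(\sigma)\big)\, \kappa(\chi_0 \otimes y_0) = 0. \]
   But $\kappa(\chi_0 \otimes y_0) \ne 0$, because $\ord q \ne 0$. Hence $c_i = c_i'$.
  \end{proof}

  \begin{lemma}
   \label{lem:span}
   The vectors $c(\sigma) = (c_1(\sigma), \dots, c_s(\sigma))$, for $\sigma \in \ker \psi$, span $\Qp^s$.
  \end{lemma}

  \begin{proof}
   Otherwise there is a non-zero $a \in \Zp^s$ such that the cocycle $c_a = \sum a_i c_i$ vanishes on $\ker \psi$. Then $c_a(\sigma\sigma') = c_a(\sigma'\sigma)$ for all $\sigma, \sigma'$, which reads
   \[ (\psi(\sigma') - 1)\, c_a(\sigma) = (\psi(\sigma) - 1)\, c_a(\sigma'). \]
   Since $\psi \ne 1$, we may rescale $a$ so that $c_a$ is a coboundary.

   The action on $Y$ factors through the image of $\Gal(L_0)$ in $\Gal(K_0)$, which is open. We can identify this image with $\Gal(K')$, where $K'$ is the perfect closure of a finite extension of $K_0$. The Kummer sequence on $\KK$-points gives an injection
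   \[ E(K') / p^n E(K') \hookrightarrow H^1\big(\Gal(K'), E[p^n](\KK)\big), \]
   and by the definition of $M[p^n]$ it sends $P_i$ to the class of $c_i y_0$. So $\sum a_i P_i$ vanishes in $E(K') / p^n E(K')$ for all $n$. However, a non-isotrivial elliptic curve over a global function field has a finitely generated group of points over the perfect closure \cite{ghioca}, and $E$ is non-isotrivial since $\ord j(q) < 0$. Thus $\sum a_i P_i = 0$ in $E(K') \otimes \Zp$, contradicting the independence of the $P_i$.
  \end{proof}

  \begin{proof}[Proof of Theorem \ref{thmC}]
   By Lemma \ref{lem:action}, the map $\chi_i \mapsto y_i$ identifies $X$ with $Y$ as a Galois module, and both $\beta$ and $\kappa$ factor through $\Sym^2 Y$. We extend scalars to $\Qp$, and regard $V = \Sym^2 Y \otimes \Qp$ as the space of quadratic forms in the variables $y_0, \dots, y_s$. The kernel $I$ of $\kappa$ on $V$ is Galois-stable, and $y_0^2 \notin I$. We claim that $\beta - \kappa$ is injective on $V$.

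   Suppose that $\beta(b) = \kappa(b)$. Then $\kappa(b)$ is Galois-invariant, so $(\sigma - 1) b \in I$ for all $\sigma \in \Gal(L_0)$. For $c \in \Qp^s$, let $D_c = y_0 \sum_{i \ge 1} c_i\, \partial / \partial y_i$. An element $\sigma \in \ker \psi$ acts unipotently on $V$, with logarithm $D_{c(\sigma)}$, and this logarithm is a polynomial in $\sigma - 1$ without constant term. By Lemma \ref{lem:span}, it follows that
   \[ D_c I \subset I \quad \text{and} \quad D_c b \in I \qquad \text{for all } c \in \Qp^s. \]
   If $b$ involves a monomial $y_i y_j$ with $i, j \ge 1$, then some $D_c D_{c'} b$ is a non-zero multiple of $y_0^2$, which is impossible. If not, but $b$ involves some $y_0 y_i$ with $i \ge 1$, then the same applies to some $D_c b$. So $b$ is a multiple of $y_0^2$, and then $(\psi(\sigma)^2 - 1) b \in I$ forces $b = 0$. This proves the claim.

   Proposition \ref{prop:difference} now shows that the periods of $M$ generate a field of transcendence degree at least $\dim V = \tfrac{(s+1)(s+2)}{2}$ over $\KK$. The theorem follows by Lemma \ref{lem:duplication}.
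  \end{proof}

\section{Two examples}

 \subsection{Euler's product modulo $p$}

  The Hasse invariant has weight $p - 1$ and $q$-expansion 1. So if $\Delta(q) = q \prod_{n \ge 1} (1 - q^n)^{24}$, then $\Delta(q)^{p-1}$ is a non-constant rational function of $j(q)$ over $\Fp$. We apply \eqref{eq:modular} to the elements $q_i = t (1 + t)^i$, no two of which have a common positive power. It follows that the power series
  \[ \prod_{n \ge 1} \big(1 - t^n (1 + t)^{in}\big) \in \Fp[[t]], \qquad i = 0, 1, 2, \dots, \]
  are algebraically independent over $\Fp(t)$. The $q_i$ generate a group of rank only 2, so this example needs Theorem \ref{thmB} rather than Theorem \ref{thmA}.

 \subsection{The Legendre curve}

  Let $p$ be odd, and let $E$ be the curve $y^2 = x(x + 1)(x + t^{p+1})$, which has multiplicative reduction at $t = 0$. Ulmer \cite{ulmer} has shown that the points
  \[ \big(\zeta t,\ \zeta t (1 + \zeta t)^{(p+1)/2}\big), \qquad \zeta^{p+1} = 1, \]
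  generate a group of rank $p - 1$. Choose $p - 1$ independent points among these, and let $u_1, \dots, u_{p-1}$ be their Tate parameters. By Theorem \ref{thmC}, the $\tfrac{p(p+1)}{2}$ elements $q$, $u_i$, $\theta(u_i)$ and $\theta(u_i u_j)$, for $i < j$, are algebraically independent over $\Fp(t)$.

\begin{thebibliography}{BDGP96}

\bibitem[AT99]{AT} J.-P.~Allouche and D.~Thakur, \emph{Automata and transcendence of the Tate period in finite characteristic}, Proc. Amer. Math. Soc. \textbf{127} (1999), 1309--1312.

\bibitem[Ax71]{ax} J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. \textbf{93} (1971), 252--268.

\bibitem[BDGP96]{BDGP} K.~Barr\'e-Sirieix, G.~Diaz, F.~Gramain and G.~Philibert, \emph{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. \textbf{124} (1996), 1--9.

\bibitem[Ber97]{bertrand} D.~Bertrand, \emph{Theta functions and transcendence}, Ramanujan J. \textbf{1} (1997), 339--350.

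\bibitem[BL91]{BL} S.~Bosch and W.~L\"utkebohmert, \emph{Degenerating abelian varieties}, Topology \textbf{30} (1991), 653--698.

\bibitem[Cha03]{chai} C.-L.~Chai, \emph{Families of ordinary abelian varieties: canonical coordinates, $p$-adic monodromy, Tate-linear subvarieties and Hecke orbits}, preprint, 2003.

\bibitem[Cre92]{crew} R.~Crew, \emph{$F$-isocrystals and their monodromy groups}, Ann. Sci. \'Ecole Norm. Sup. \textbf{25} (1992), 429--464.

\bibitem[D'A20]{daddezio20} M.~D'Addezio, \emph{The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals}, Selecta Math. \textbf{26} (2020).

\bibitem[D'A23]{daddezio23} M.~D'Addezio, \emph{Parabolicity conjecture of $F$-isocrystals}, Ann. of Math. \textbf{198} (2023), 619--656.

\bibitem[Del74]{deligne} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES \textbf{44} (1974), 5--77.

\bibitem[\'Ete02]{etesse} J.-Y.~\'Etesse, \emph{Descente \'etale des $F$-isocristaux surconvergents et rationalit\'e des fonctions $L$ de sch\'emas ab\'eliens}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002), 575--603.

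\bibitem[Ghi10]{ghioca} D.~Ghioca, \emph{Elliptic curves over the perfect closure of a function field}, Canad. Math. Bull. \textbf{53} (2010), 87--94.

\bibitem[Kis93]{kisilevsky} H.~Kisilevsky, \emph{Multiplicative independence in function fields}, J. Number Theory \textbf{44} (1993), 352--355.

\bibitem[Kow19]{kowalski} P.~Kowalski, \emph{Ax--Schanuel condition in arbitrary characteristic}, J. Inst. Math. Jussieu \textbf{18} (2019), 1157--1213.

\bibitem[MPT19]{MPT} N.~Mok, J.~Pila and J.~Tsimerman, \emph{Ax--Schanuel for Shimura varieties}, Ann. of Math. \textbf{189} (2019), 945--978.

\bibitem[PT16]{PT} J.~Pila and J.~Tsimerman, \emph{Ax--Schanuel for the $j$-function}, Duke Math. J. \textbf{165} (2016), 2587--2605.

\bibitem[Ray94]{raynaud} M.~Raynaud, \emph{1-motifs et monodromie g\'eom\'etrique}, Ast\'erisque \textbf{223} (1994), 295--319.

\bibitem[Tat95]{tate} J.~Tate, \emph{A review of non-Archimedean elliptic functions}, in: Elliptic curves, modular forms, and Fermat's last theorem, International Press, 1995, 162--184.

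\bibitem[Tha96]{thakur} D.~Thakur, \emph{Automata-style proof of Voloch's result on transcendence}, J. Number Theory \textbf{58} (1996), 60--63.

\bibitem[Ulm14]{ulmer} D.~Ulmer, \emph{Explicit points on the Legendre curve}, J. Number Theory \textbf{136} (2014), 165--194.

\bibitem[Vol96]{voloch} J.~F.~Voloch, \emph{Transcendence of elliptic modular functions in characteristic $p$}, J. Number Theory \textbf{58} (1996), 55--59.

\bibitem[Zar14]{zarhin} Yu.~G.~Zarhin, \emph{Abelian varieties over fields of finite characteristic}, Cent. Eur. J. Math. \textbf{12} (2014), 659--674.

\end{thebibliography}

\end{document}
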